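# Sharp Komlós–Major–Tusnády approximation for non-stationary time series in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how closely the partial sums of a time series in $\mathbb R^d$ can be coupled with a Gaussian process of the same covariance, given $p>2$ moments and functional dependence tails of order $m^{-A}$. Up to logarithms, the optimal error is $\sqrt n\,(d/n)^{\min(a,\,1/2-1/p)}$, where $a=A$ if $d=1$ and $a=A/(1+A)$ if $d\ge2$. No stationarity or non-degeneracy is assumed. In fixed dimension, the rate $n^{1/p}$ holds without logarithms as soon as $a>1/2-1/p$. Earlier results required $A$ to grow linearly in $p$. We also prove Sakhanenko's inequality in $\mathbb R^d$ with arbitrary covariances and the optimal dimension factor.

## 1. Introduction

Let $(\varepsilon_j)_{j\in\mathbb Z}$ be independent. Let $X_1,\dots,X_n$ be centered $\mathbb R^d$-valued measurable functions of them, and put $S_k=X_1+\dots+X_k$. We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm and $\|Z\|_p=(\mathbb E|Z|^p)^{1/p}$.

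Let $X_i^{(j)}$ be $X_i$ with $\varepsilon_j$ replaced by an independent copy. Fix $p>2$. Wu's functional dependence measure [W] is $\delta(k)=\sup_i\|X_i-X_i^{(i-k)}\|_p$. We assume
$$\Theta_m:=\sum_{|k|\ge m}\delta(k)\le \Theta\,(m+1)^{-A}\qquad(m\ge0).\tag{1}$$
We study
$$\Delta_p(X)=\inf\Big\|\max_{k\le n}|S_k-G_k|\Big\|_p ,$$
where the infimum is over couplings of $(S_k)$ with the centered Gaussian process $(G_k)$ of the same covariance.

### Previous results

**Independent summands.** For $d=1$, the optimal rate $n^{1/p}$ is due to Komlós, Major and Tusnády [KMT] and Sakhanenko [S]. The multivariate versions for general $p$ [E, GZ] assume identical distributions or regular covariances.

**Time series in fixed dimension.** Put
$$\tau_p=\frac{p^2-4+(p-2)\sqrt{p^2+20p+4}}{8p},$$
so that $\tau_p\sim p/4$ as $p\to\infty$. The rate $o(n^{1/p})$ was known in the following cases.

- Stationary series with $p<4$ and $A>(p-2)/(8-2p)$ (Liu and Lin [LL]).
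- Stationary scalar series with $A>\max(1,\tau_p)$, with a logarithmic refinement at the boundary (Berkes, Liu and Wu [BLW]).
- Non-stationary vector series with $A>\tau_p$ and covariance eigenvalues bounded below, with a non-explicit Gaussian process (Karmakar and Wu [KW]).
- Non-stationary scalar series with $A>\max(1,\tau_p)$ and linearly growing block variances, with explicit Gaussian processes (Bonnerjee, Karmakar and Wu [BKW]). Without linear growth, they require a larger exponent in general, and lose $\sqrt{\log n}$ when using the covariances of $X$.

Cuny, Dedecker and Merlevède [CDM] treat random iterates under different coupling coefficients.

**Growing dimension.** Mies and Steland [MS] obtain the error $\sqrt{n\log n}\,(d/n)^{\chi}$ with $\chi<1/6$. For the single sum $S_n$ see [LYZ, J]; for random fields see [BK].

### New results

Put
$$\kappa=\frac12-\frac1p,\qquad \lambda=\log(en),\qquad a=\begin{cases}A,&d=1,\\ A/(1+A),&d\ge2.\end{cases}$$

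**Theorem 1.** Let $p>2$, $A>0$ and $1\le d\le n$, and assume (1). There are $C,c>0$, depending only on $p$ and $A$, such that:

(i) if $a>\kappa$, then $\Delta_p(X)\le C\Theta\sqrt n\,(d/n)^{\kappa}\,\big[1+(d/n)^c\lambda^C\big]$;

(ii) if $a\le\kappa$, then $\Delta_p(X)\le C\Theta\sqrt n\,(d/n)^{a}\,\lambda^C$.

**Theorem 2.** For all such $p,A,d,n$ there is a causal sequence satisfying (1) with $\Theta=1$ such that every coupling with any Gaussian process $(G_k)$ satisfies
$$\max_{k\le n}\|S_k-G_k\|_2\ge c_{p,A}\sqrt n\,(d/n)^{\min(a,\kappa)}.$$

The critical decay exponent for the rate $n^{1/p}$ is therefore
$$\frac{p-2}{2p}\quad(d=1),\qquad\qquad \frac{p-2}{p+2}\quad(d\ge2).$$
In particular, $A=1/2$ suffices for all $p$ when $d=1$, and $A=1$ suffices for all $p$ and $d$.

**Theorem 3.** If $\xi_1,\dots,\xi_n$ are independent centered vectors in $\mathbb R^d$ and $p>2$, then
$$\Delta_p(\xi)^p\le C_p\,d^{p/2-1}\sum_i\mathbb E|\xi_i|^p .$$

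The factor $d^{p/2-1}$ is optimal by the first example in Section 8.

**Corollary 4.** Fix $d$ and let $a>\kappa$. Suppose a triangular array satisfies (1) uniformly in $n$, and that $\max_i\mathbb E|X_i|^p1\{|X_i|^p>\epsilon n\}\to0$ for every $\epsilon>0$. Each of the following processes can be coupled with $(S_k)$ so that $\max_{k\le n}|S_k-G_k|=o_{\mathbb P}(n^{1/p})$:

(a) the centered Gaussian process with the covariance of $(S_k)$;

(b) the process with independent increments $N(0,\operatorname{Cov}D_j)$, where $D_j=P_jS_n$ and $P_j=\mathbb E[\,\cdot\mid\varepsilon_i,i\le j]-\mathbb E[\,\cdot\mid\varepsilon_i,i<j]$;

(c) $G_k=\mathbb B(\mathbb ES_k^2)$ for a standard Brownian motion $\mathbb B$, provided $d=1$ and $A>1-2/p$.

This removes both the non-singularity conditions and the logarithmic loss from the approximations of [BKW], under much weaker decay.

**Corollary 5.** Let the $\varepsilon_j$ be i.i.d., and let $X_i=g((\varepsilon_{i+j})_j)\in\mathbb R^d$ be centered and satisfy (1) with $a>\kappa$. Put $\Sigma_\infty=\sum_k\operatorname{Cov}(X_0,X_k)$. On an extension of the probability space there are i.i.d. $\zeta_i\sim N(0,\Sigma_\infty)$ with
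$$S_n-\sum_{i\le n}\zeta_i=o(n^{1/p})\quad\text{almost surely.}$$
This can fail when $A\le\kappa$, so for $d=1$ the condition is exact.

The method also applies to the multivariate empirical distribution function.

**Theorem 6.** Let $F_n$ be the empirical distribution function of $n$ i.i.d. observations from any distribution function $F$ on $\mathbb R^\nu$. There is a coupling with the $F$-Brownian bridge $\mathbb G$ such that
$$\mathbb E\sup_x\big|\sqrt n(F_n(x)-F(x))-\mathbb G(x)\big|\le C_\nu\, n^{-1/2}\lambda^{\nu+3}.$$

Rates of this type are classical for $\nu=1$ [KMT] and for the uniform law on the square [T]. For $\nu\ge3$, the best earlier rate known to me is $n^{-1/6}$ up to logarithms [DMR].

I do not determine the optimal logarithmic factors in Theorems 1(ii) and 6. I also leave open whether stationarity or non-degeneracy lowers the threshold for $d\ge2$.

**Method.** We reveal all innovations simultaneously through Wright–Fisher diffusions. The whole path, written in dyadic coordinates, becomes the terminal value of one continuous martingale. We apply to it the coupling of Eldan, Mikulincer and Zhai [EMZ]; see also [BG]. The key estimate, Lemma 7, bounds the error of that coupling in each direction, independently of the ambient dimension.

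## 2. Notation and standard tools

For a finite sequence $Z$, write $Z_I=\sum_{i\in I}Z_i$ and $Z^\star=\max_k|Z_{[1,k]}|$. Let $Z^g$ be a centered Gaussian sequence with the covariance of $Z$. Let $\mathcal W_p(Z,Z')$ be the infimum of $\|(Z-Z')^\star\|_p$ over couplings. It satisfies the triangle inequality, and $\Delta_p(Z)=\mathcal W_p(Z,Z^g)$.

We use the Burkholder and Burkholder–Davis–Gundy (BDG) inequalities in Euclidean spaces, where the constants are dimension-free. For continuous martingales, the upper constant in $L^q$ is $C\sqrt q$ for $q\ge2$.

**Gaussian comparison.** If centered sequences $Z,Z'$ are defined on one space, then $(Z,Z')^g$ couples $Z^g$ and $Z'^g$ with difference $(Z-Z')^g$. A centered Gaussian vector satisfies $\|G\|_q\le C\sqrt q\|G\|_2$. Hence, for sequences of length at most $n$,
$$\begin{aligned}\mathcal W_p(Z^g,Z'^g)&\le C\sqrt\lambda\max_k\|(Z-Z')_{[1,k]}\|_2,\\ \Delta_p(Z)&\le\Delta_p(Z')+\|(Z-Z')^\star\|_p+\mathcal W_p(Z^g,Z'^g).\end{aligned}\tag{2}$$
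In particular, $\Delta_p$ is continuous under $L^p$ convergence, and $\Delta_p(Z)\le C\sqrt\lambda\,\mathcal W_p(Z,G)$ for every centered Gaussian sequence $G$.

**Chaining.** Every initial interval is a disjoint union of dyadic intervals of distinct lengths. Therefore
$$\|Z^\star\|_p\le\sum_{m=1,2,4,\dots}\Big(\sum_{I\text{ dyadic},\,|I|=m}\|Z_I\|_p^p\Big)^{1/p}.\tag{3}$$

**Nonnegative sums.** Call a family *piecewise independent* if it splits into at most seven independent subfamilies. For such $u_i\ge0$ and $q\ge1$, the Rosenthal and Chernoff inequalities give
$$\Big\|\sum u_i\Big\|_q\le C_q\Big[\sum\mathbb Eu_i+\Big(\sum\mathbb Eu_i^q\Big)^{1/q}\Big],\qquad \Big\|\sum u_i\Big\|_q\le C\Big[\sum\mathbb Eu_i+q\max_i\|u_i\|_\infty\Big].\tag{4}$$

**Tree coordinates.** Let $K$ be a power of two, $h=1+\log_2K$, and $\mathcal D$ the set of dyadic subintervals of $[1,K]$. Define $\iota_b,U_k:\mathbb R^d\to(\mathbb R^d)^{\mathcal D}$ as follows. Put $\iota_bx=(1_{b\in I}\,x)_I$. Let $U_kx$ equal $x$ on the intervals of the dyadic decomposition of $[1,k]$, and $0$ elsewhere. Then
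$$\|\iota_b\|_{\rm op},\ \|U_k\|_{\rm op}\le\sqrt h,\qquad U_k^{\mathsf T}\sum_b\iota_bZ_b=Z_{[1,k]}.\tag{5}$$

## 3. A directional coupling estimate

Let $M=\int_\Lambda\Gamma_t\,dB_t$, where $\Lambda$ is a bounded time interval, $B$ is a Brownian motion, and $\Gamma$ is a bounded progressive matrix process. Put $\Sigma_t=\Gamma_t\Gamma_t^{\mathsf T}$ and $\bar\Sigma_t=\mathbb E\Sigma_t$.

After enlarging the filtration by an independent Brownian motion, we can write $M=\int_\Lambda\Sigma_t^{1/2}dW_t$ for a Brownian motion $W$ of that filtration. As in [EMZ], $G=\int_\Lambda\bar\Sigma_t^{1/2}dW_t$ is Gaussian with the covariance of $M$. For a deterministic matrix $U$ and $q\ge2$, BDG gives
$$\|U^{\mathsf T}(M-G)\|_q\le C\sqrt{q|\Lambda|}\,\sup_{t\in\Lambda}\big\|(\Sigma_t^{1/2}-\bar\Sigma_t^{1/2})U\big\|_q.\tag{6}$$

**Lemma 7.** Let $\Sigma$ be a random positive semidefinite matrix with mean $\bar\Sigma$. Let $\mathcal V$ be a $\bar\Sigma$-invariant subspace and $\alpha>0$. Suppose every deterministic matrix $V$ with columns in $\mathcal V$ satisfies
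$$\|(\Sigma-\bar\Sigma)V\|_q\le\alpha|\bar\Sigma^{1/2}V|+\alpha^2|V|.\tag{7}$$
Then every deterministic $U$ with $d$ columns, all in $\mathcal V$, satisfies
$$\|(\Sigma^{1/2}-\bar\Sigma^{1/2})U\|_q\le C\alpha\sqrt d\,\|U\|_{\rm op}\log\Big(e+\frac{\operatorname{tr}\bar\Sigma}{d\alpha^2}\Big),$$
where $C$ is absolute.

*Proof.* Assume $\|U\|_{\rm op}=1$. The integral formula for the square root gives $\Sigma^{1/2}-\bar\Sigma^{1/2}=\pi^{-1}\int_0^\infty x^{-1/2}\Psi_x\,dx$, where
$$\Psi_x=\Sigma(\Sigma+x)^{-1}-\bar\Sigma(\bar\Sigma+x)^{-1}=x(\Sigma+x)^{-1}(\Sigma-\bar\Sigma)(\bar\Sigma+x)^{-1}.$$
The first expression shows $\|\Psi_x\|_{\rm op}\le1$. So the range $x\le\alpha^2$ contributes at most $\alpha\sqrt d$.

The second expression shows $|\Psi_xU|\le|(\Sigma-\bar\Sigma)V_x|$, where $V_x=(\bar\Sigma+x)^{-1}U$. This matrix is deterministic, has columns in $\mathcal V$, and satisfies
$$|V_x|\le\frac{\sqrt d}x,\qquad|\bar\Sigma^{1/2}V_x|\le\min\Big(\sqrt{\frac dx},\ \frac{\sqrt{\operatorname{tr}\bar\Sigma}}{x}\Big).$$
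Apply (7) and integrate over $x\ge\alpha^2$, switching between the last two bounds at $x_1=\alpha^2+\operatorname{tr}\bar\Sigma/d$. The result is at most $\alpha\sqrt d\,[4+\log(x_1/\alpha^2)]$. ∎

**Lemma 8.** Let $(\mathsf A_i,\mathsf B_i)$ be finitely many piecewise independent pairs of bounded random matrices with $\|\mathsf B_i\|_{\rm op}\le\rho$. Put $\bar\Sigma=\sum_i\mathbb E\mathsf B_i\mathsf B_i^{\mathsf T}$. For deterministic $V$ and $q\ge2$,
$$\Big\|\sum_i(\mathsf A_i\mathsf B_i^{\mathsf T}-\mathbb E\mathsf A_i\mathsf B_i^{\mathsf T})V\Big\|_q\le Cq\,\big\|\max_i\|\mathsf A_i\|_{\rm op}\big\|_{2q}\,\big(|\bar\Sigma^{1/2}V|+\rho|V|\big).$$

*Proof.* Apply symmetrization and the Khintchine–Kahane inequality in each independent subfamily, and then Hölder's inequality. The left side is at most
$$C\sqrt q\,\big\|\max_i\|\mathsf A_i\|_{\rm op}\big\|_{2q}\Big\|\sum_i|\mathsf B_i^{\mathsf T}V|^2\Big\|_q^{1/2}.$$
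The last sum has mean $|\bar\Sigma^{1/2}V|^2$ and terms at most $\rho^2|V|^2$. Apply (4). ∎

In particular, if $\Gamma$ consists of independent blocks of columns, each of norm at most $\rho$, then $\Sigma=\Gamma\Gamma^{\mathsf T}$ satisfies (7) on the whole space with $\alpha=Cq\rho$.

## 4. Proof of Theorem 3

By continuity of $\Delta_p$, we may assume each $\xi_i$ has finite support.

Reveal $\xi_i$ by successive binary splits of its support. Each nonzero step of the resulting martingale takes two values on a line through the current position. Realize that step by running a scalar Brownian motion along the line until it hits one of them. With independent Brownian motions $B_i$, this gives
$$\xi_i=\int_0^\infty\theta_i(t)\,dB_i(t),\qquad|\theta_i(t)|=1_{t<T_i},$$
where $\theta_i$ is adapted to $B_i$. By BDG and Doob's inequality, $w_i:=\mathbb ET_i^{p/2}\le C\mathbb E|\xi_i|^p$. By scaling we may assume $\sum_iw_i=d$. It then suffices to prove $\Delta_p(\xi)\le C\sqrt d$.

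Let $\Lambda_0=(1,\infty)$ and $\Lambda_r=(4^{-r},4^{1-r}]$ for $r\ge1$. Put $\xi_i^r=\int_{\Lambda_r}\theta_i\,dB_i$. We construct sequences $\zeta^r$ distributed as $(\xi^r)^g$ and independent over $r$. Their sum is then distributed as $\xi^g$.

**The range $r=0$.** Since $(T_i-1)_+\le T_i^{p/2}$, Doob's inequality, BDG and (4) give
$$\|(\xi^0)^\star\|_p\le C\Big\|\sum_i(T_i-1)_+\Big\|_{p/2}^{1/2}\le C\sqrt d .$$
Take $\zeta^0$ independent of everything else. It satisfies the same bound, by Doob's inequality and Gaussian moment equivalence.

**The ranges $r\ge1$.** Partition $[1,n]$ into $K\le C2^{rp}$ consecutive intervals, each either a singleton or of total weight $\sum w_i\le d2^{-rp}$. To do so, isolate the indices at which the cumulative weight reaches or crosses a new multiple of $d2^{-rp}$. Add empty intervals to make $K$ a power of two, so that $h\le Cr$. Let $b(i)$ be the number of the interval containing $i$.

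Let $\Gamma_t$ have columns $\iota_{b(i)}\theta_i(t)$. They are independent and have norm at most $\sqrt h$. Since $\mathbb P(T_i>4^{-r})\le2^{rp}w_i$, we have $\operatorname{tr}\bar\Sigma_t\le h2^{rp}d$ on $\Lambda_r$. Lemmas 7 and 8 and (6), with $q=2p$, give
$$\|U_k^{\mathsf T}(M-G)\|_{2p}\le Cr^22^{-r}\sqrt d\qquad(k\le K).$$

Using fresh randomness, write $G=\sum_i\iota_{b(i)}\zeta^r_i$ with $\zeta^r$ distributed as $(\xi^r)^g$. The vectors $G$ for different $r$ are independent, because they integrate deterministic functions over disjoint time intervals against Brownian motions of one filtration.

The last display controls the error at the endpoints of the partition. Inside an interval $I$ that is not a singleton, the maximal partial sum of $\xi^r$ has $L^{2p}$ norm at most
$$C2^{-r}\Big\|\sum_{i\in I}1\{T_i>4^{-r}\}\Big\|_p^{1/2}\le C2^{-r}\sqrt d ,$$
by Doob's inequality, BDG and (4). The final bound also holds for $\zeta^r$. Hence
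$$\|(\xi^r-\zeta^r)^\star\|_{2p}\le CK^{1/(2p)}r^22^{-r}\sqrt d\le Cr^22^{-r/2}\sqrt d .$$
Summing over $r$ finishes the proof. ∎

## 5. The Wright–Fisher embedding

Let $\eta_1,\dots,\eta_K$ be independent and finitely valued. Run independent neutral Wright–Fisher diffusions $\mu_{b,t}$ without mutation [EK, Chapter 10], started from the laws of the $\eta_b$. These are martingales in the probability simplex satisfying
$$d\mu_{b,t}(f)=\sum_z\sqrt{\mu_{b,t}(z)}\,\big(f(z)-\mu_{b,t}(f)\big)\,dB_{b,z}(t).$$

Put $\mu_t=\bigotimes_b\mu_{b,t}$. For a vector-valued function $F$, the integral $\mu_t(F)$ is multilinear in the factors. So Itô's formula gives
$$\mu_T(F)=\mathbb EF+\sum_b\int_0^T\gamma_b[F]\,dB_b .$$
Here $\gamma_b[F]$ is the matrix with columns $\sqrt{\mu_{b,t}(z)}\,\big(\mu_t(F|_{\eta_b=z})-\mu_t(F)\big)$.

For a set $J$ of indices, let $\gamma_J=(\gamma_b)_{b\in J}$ be the concatenated matrix, and put $\mathcal M_J=\sigma(\mu_{b,t}:b\in J)$. Let $E_J$ be conditional expectation given the variables indexed by $J$, and let $Q_J=1-E_{J^c}$. These operators commute. For $p\ge2$ we have three properties.

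**(W1)** $|\gamma_J[F]|^2\le\mu_t(|F|^2)$ and $\|\gamma_J[F]\|_p\le\|Q_JF\|_p$.

The first bound is Bessel's inequality in $L^2(\mu_t)$ for the orthogonal projections onto centered functions of one coordinate. The second follows from $\gamma_J[F]=\gamma_J[Q_JF]$, Jensen's inequality and $\mathbb E\mu_t=\mu_0$.

**(W2)** If $b\in J$, then $\mathbb E[\gamma_b[F]\mid\mathcal M_J]=\gamma_b[E_JF]$.

This follows from multilinearity in the factors outside $J$.

**(W3)** If $\eta$ is drawn from $\mu_T$, then it has the original law, and
$$\|F(\eta)-\mu_T(F)\|_p\le2(Ke^{-T})^{1/p}\|F\|_p .$$

To see this, let $\eta'$ be a second, conditionally independent draw. Itô's formula gives
$$\mathbb E\,\mu_{b,T}(z)(1-\mu_{b,T}(z))=e^{-T}\mu_{b,0}(z)(1-\mu_{b,0}(z)).$$
Hence $\mathbb P(\eta'\ne\eta\mid\eta)\le Ke^{-T}$. By Jensen's inequality and symmetry, the norm in question is at most $\|F(\eta)-F(\eta')\|_p\le2\|F(\eta)1_{\eta\ne\eta'}\|_p$.

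**Proof of Theorem 6.** By marginal quantile transforms, we may assume the observations $Z_i$ lie in $(0,1]^\nu$ and have uniform marginals. Put $h=1+\lceil\log_2n\rceil$. Let $\phi(z)=(1_{z\in R})_R$, where $R$ runs over products of dyadic intervals of length at least $2^{1-h}$. Then $|\phi|=h^{\nu/2}$. The indicator of each of the at most $(2n)^\nu$ grid orthants is $\langle u,\phi\rangle$ for some $u$ with $|u|\le h^{\nu/2}$.

Embed $\Xi=\sum_i(\phi(Z_i)-\mathbb E\phi(Z_i))$, with $\eta_i$ the grid cell of $Z_i$ and $T=C\lambda$. The matrices $\gamma_i[\Xi]=\gamma_i[\phi(Z_i)]$ are independent and have norm at most $h^{\nu/2}$. Take $q=\max(2,\lambda)$. Lemma 8, Lemma 7 with one column, and (6) give
$$\|\langle u,\mu_T(\Xi)-G\rangle\|_q\le C\lambda^{\nu+3}.$$
Taking the maximum over grid orthants costs a factor $(2n)^{\nu/q}\le C$. By (W3), $\|\Xi-\mu_T(\Xi)\|_2\le C$. Add to $G$ an independent Gaussian vector with the covariance of this remainder. The result has the covariance of $\Xi$, so it extends to a version of $\sqrt n\,\mathbb G$.

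Rounding $x$ to the grid changes $n(F_n-F)$ by at most $\nu$ plus the number of observations in $\nu$ slabs. Each slab count has mean at most one, so their expected maximum is at most $C\lambda$. Since $\|\mathbb G(x)-\mathbb G(y)\|_2^2\le\sum_j|x_j-y_j|$, Dudley's entropy bound shows that the expected maximal change in $\sqrt n\,\mathbb G$ is at most $C\sqrt\lambda$. ∎

## 6. Proof of Theorem 1

Assume $\Theta=1$, and pad with zeros so that $n$ is a power of two. In case (i), decrease $A$ if necessary so that $\kappa<a<1/2$. Thus $a<1/2$ in all cases, and $A<1$. Put $N=n/d$. In this section $u\lesssim v$ means $u\le C\lambda^Cv$, with $C=C(p,A)$.

### 6.1 Preparations

Define $E_J$ and $Q_J$ relative to the $\varepsilon_j$. For an interval $I$, let $3I$ be the union of $I$ and its two adjacent translates. For a dyadic interval $I$, let $I^+$ be its parent. The sets $3I^+$, for dyadic $I$ of one length, split into seven families of disjoint sets. This is the source of all piecewise independence below.

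Revealing the variables in $J$ one at a time, Burkholder's inequality gives
$$\|Q_JX_I\|_p^2\le C\sum_{j\in J}\Big(\sum_{i\in I}\delta(i-j)\Big)^2\le C\,\Theta_{\operatorname{dist}(I,J)}^2\min(|I|,|J|).\tag{8}$$
In particular $\|X_I\|_p\le C|I|^{1/2}$. For every interval $I$ we deduce
$$\|Q_{I^c}X_I\|_p+\|Q_IX_{I^c}\|_p\le C|I|^{1/2-a},\qquad\|Q_IQ_{(3I)^c}S_n\|_p\le C|I|^{1/2-A}.\tag{9}$$
For the first bound, (8) bounds both squared norms by $C\sum_{m\le|I|}\Theta_m^2+C|I|\Theta_{|I|}^2$. For the second, split $S_n$ according to whether $\operatorname{dist}(i,I)\le|I|/2$. Apply (8) with $J=(3I)^c$ to the near part and with $J=I$ to the far part.

Let $X'_i=E_{[1,n]}X_i$. This sequence still satisfies (1), and $\|(X-X')_I\|_p\le2\|Q_{I^c}X_I\|_p$. By (3) and (9),
$$\|(X-X')^\star\|_p\le\begin{cases}Cn^{1/p}&\text{in case (i)},\\ C\lambda n^{1/2-a}&\text{in case (ii)}.\end{cases}\tag{10}$$
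The Gaussian term in (2) is at most $C\sqrt\lambda\,n^{1/2-a}$. So we may assume that $X$ depends only on $\varepsilon_1,\dots,\varepsilon_n$.

**Parameters.** We choose a block length $L$ and a truncation level $\beta$. The constant $C_0\ge1$ is fixed below.

- In case (i), $L$ is the largest power of two not exceeding $N^{1/(2p)}$, and $\beta=C_0N^{1/p}L^{2(\kappa-a)/p}$.
- In case (ii), $L=1$ and $\beta=C_0N^{1/2-a}$.

In both cases
$$\beta\ge C_0L^{3/2},\qquad\beta\ge N^{1/2-a},\qquad\beta^p\ge NL^{2(\kappa-a)}\ge NL^{p(\kappa-a)}.\tag{11}$$
Call a quantity *negligible* if it is $\lesssim\sqrt d\,\beta$. By (11), both $n^{1/2-a}$ and $n^{1/p}L^{\kappa-a}$ are negligible. In case (i), $\beta\le CN^{1/p-c}$ with $c=(a-\kappa)/p^2$. It therefore suffices to prove that $\Delta_p(X)$ is at most $Cd^\kappa n^{1/p}$ plus a negligible term.

The *blocks* are the $K=n/L$ dyadic intervals $b$ of length $L$. We identify them with their numbers $1,\dots,K$. Let $\eta_b=(\varepsilon_j)_{j\in b}$, let $X_b$ be the block sum, and let $\omega_b$ be the largest norm of a partial sum of $(X_i)_{i\in b}$.

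**Lemma 9.** There is $C_1=C_1(p,A)$ such that $\|(\omega_b-C_1L^{3/2})_+\|_p\le CL^{1/p}$.

*Proof.* This is clear for $L=1$. Otherwise $A>\kappa$. Let $I_m(i)$ be the dyadic interval of length $m$ containing $i$. For $i\in b$,
$$X_i=E_{3I_1(i)}X_i+\sum_{m<L}\big(E_{3I_{2m}(i)}-E_{3I_m(i)}\big)X_i+Q_{(3b)^c}X_i,$$
where $m$ runs over powers of two.

Fix $m$. For dyadic $I\subset b$ of length $m$, let $u_I$ be the maximal partial sum within $I$ of the terms indexed by $m$. By (8), their sum over any subinterval $I'\subset I$ has $L^p$ norm at most $C|I'|^{1/2}m^{-A}$. So (3) gives $\|u_I\|_p\le Cm^{1/2-A}$. Thus $\sum_I\mathbb Eu_I^p\le y_m^p$, where $y_m=CL^{1/p}m^{\kappa-A}$. Now
$$\sum_Iu_I\le Ly_m+\sum_Iu_I1\{u_I>y_m\},$$
and the last sum has $L^p$ norm at most $Cy_m$ by (4).

The first and last terms of the decomposition obey the same bounds, with $m=1$ and $m=L$ respectively. Since $\sum_my_m\le CL^{1/p}$, the lemma follows. ∎

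Hence $\|\max_b\omega_b\|_p\le C_1L^{3/2}+Cn^{1/p}$. Each partial sum within a block has $L^2$ norm at most $C\sqrt L$. By (2), it suffices to treat the sequence of block sums $(X_b)$.

Fix $C_0=\max(1,2C_1)$. Put $Y_b=E_bX_b$ and $R_b=X_b-Y_b$. Let $H_b$ and $\hat Y_b$ be the centered versions of $Y_b1\{|Y_b|>\beta\}$ and $Y_b1\{|Y_b|\le\beta\}$. Then
$$X_b=H_b+\Phi_b,\qquad\Phi_b:=\hat Y_b+R_b .$$
Lemma 9 and Jensen's inequality give
$$\mathbb E|Y_b|^p1\{|Y_b|>\beta\}\le CL.\tag{12}$$
The $H_b$ are independent, so Theorem 3 gives
$$\Delta_p(H)\le Cd^\kappa n^{1/p}.\tag{13}$$

We next approximate $\Phi$, and then decouple it from $H$.

### 6.2 The light part

**Proposition 10.** $\Delta_p(\Phi)$ is negligible.

*Proof.* From now on, dyadic intervals have length at least $L$, and sums and concatenations over them run over blocks. Put $F=\sum_b\Phi_b$. Since $Y_b$ and $H_b$ depend only on $\eta_b$, (9) gives
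$$|\hat Y_b|\le2\beta,\qquad\|\hat Y_b\|_p\le C\sqrt L,\qquad\|R_b\|_p+\|Q_bR_{[1,n]}\|_p\le CL^{1/2-a},\tag{14}$$
$$\|Q_{I^c}\Phi_I\|_p+\|Q_I\Phi_{I^c}\|_p\le C|I|^{1/2-a},\qquad\|Q_IQ_{(3I)^c}F\|_p\le C|I|^{1/2-A}.\tag{15}$$
We use only these bounds. They are preserved by conditioning on a product of finite sub-$\sigma$-fields of the $\sigma(\eta_b)$, since this is a contraction commuting with the operators involved. By continuity of $\Delta_p$, we may assume the $\eta_b$ are finitely valued.

**Step 1: localization.** Use the embedding of Section 5 with $T=(p+1)\lambda$. By (W3), $\sum_b\|\Phi_b-\mu_T(\Phi_b)\|_p\le C$. Put $Z_b=\int_0^T\gamma_b[F]\,dB_b$. For dyadic $I$,
$$\mu_T(\Phi_I)-Z_I=\sum_{b\not\subset I}\int_0^T\gamma_b[\Phi_I]\,dB_b-\sum_{b\subset I}\int_0^T\gamma_b[\Phi_{I^c}]\,dB_b .$$
By BDG, (W1) and (15), this has $L^p$ norm $\lesssim|I|^{1/2-a}$. So (3) gives
$$\|(\Phi-Z)^\star\|_p\lesssim n^{1/p}L^{\kappa-a}+n^{1/2-a},$$
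which is negligible.

By (5) and BDG, changing the integrands $\gamma_b[F]$ by $e_b$ changes the path of $Z$ by $\lesssim\sup_t\|e_{[1,n]}\|_p$, in the $L^p$ norm of the maximum. All estimates below hold at each fixed $t$, with constants independent of $t$.

**Step 2: decomposition by scale.** Put $m_0=L$ and $\gamma_b^0=\gamma_b[E_{3b}F]$. For $1\le r\le\log_2K$, put $m_r=2^{r-1}L$. For dyadic $I$ of length $m_r$, define
$$\gamma_I^r=\gamma_I[(E_{3I^+}-E_{3I})F].$$
Then $\gamma_b[F]=\sum_r\gamma_b^r$. Since $E_{3I^+}-E_{3I}=E_{3I^+}Q_{(3I)^c}$, properties (W1), (W2) and (15) give
$$\|\gamma_I^r\|_p\le Cm_r^{1/2-A},\qquad\gamma_I^r\text{ is }\mathcal M_{3I^+}\text{-measurable},\qquad\mathbb E[\gamma_I^r\mid\mathcal M_{3I}]=0.\tag{16}$$
At level zero, $\gamma_b^0=\gamma_b[\hat Y_b]+\rho_b$. By (14) and (W1), $|\gamma_b[\hat Y_b]|\le2\beta$, $\|\rho_b\|_p\le CL^{1/2-a}$ and $\|\gamma_b^0\|_2\le C\sqrt L$.

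**Step 3: truncation.** Define
$$m_*=n,\quad\beta_r=\beta\qquad(d=1);$$
$$m_*=N^{1/(1+A)},\quad\beta_r=\min\big(\beta,\ \beta^2/\sqrt{m_r}\big)\qquad(d\ge2).$$
In both cases $\beta_0=\beta$ and $L\le m_*$. For $d\ge2$, (11) gives
$$\beta\ge N^{1/2-a}=m_*^{(1-A)/2}.\tag{17}$$

Discard the levels with $m_r>m_*$, which exist only for $d\ge2$. For these, $\|\gamma^r_{[1,n]}\|_p\le C\sqrt n\,m_*^{-A}=C\sqrt d\,N^{1/2-a}$ is negligible.

Put $\hat\gamma_b^0=\gamma_b^01\{|\gamma_b^0|\le4\beta\}$. For the remaining levels $r\ge1$ and $|I|=m_r$, put
$$\hat\gamma_I^r=\gamma_I^r1\{|\gamma_I^r|\le\beta_r\}-\mathbb E\big[\gamma_I^r1\{|\gamma_I^r|\le\beta_r\}\mid\mathcal M_{3I}\big].$$
These are jointly measurable functions of $(t,\mu_t)$.

We show that the truncation error is negligible. Put $v_0=nL^{p(\kappa-a)}$ and $v_r=nm_r^{p(\kappa-A)}$ for $r\ge1$. Then $\sum_b\mathbb E|\rho_b|^p\le Cv_0$ and $\sum_I\mathbb E|\gamma_I^r|^p\le Cv_r$. At level zero, the error is at most $2|\rho_b|1\{|\rho_b|>2\beta\}$. At level $r\ge1$, it is the conditionally centered version of $\gamma_I^r1\{|\gamma_I^r|>\beta_r\}$. So (4) gives
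$$\|(\gamma^r-\hat\gamma^r)_{[1,n]}\|_p^2\le C\big(v_r\beta_r^{2-p}+v_r^{2/p}\big).$$

We claim that $v_r\beta_r^{2-p}\le d\beta^2$. This implies $v_r\le d\beta^p$, so the right side is at most $Cd\beta^2$. For $r=0$ the claim follows from (11). For $r\ge1$ it says $f(m_r)\le1$, where
$$f(m)=N\beta^{-p}m^{p(\kappa-A)}\times\begin{cases}1,&d=1,\\ \max(1,\sqrt m/\beta)^{p-2},&d\ge2.\end{cases}$$
Since $\log f$ is convex in $\log m$, it suffices to check $m=L$ and $m=m_*$. By (11), $f(L)\le1$. For $d=1$, $f(n)=(n^{1/2-A}/\beta)^p\le1$. For $d\ge2$, (17) bounds $f(m_*)$ by $m_*$ raised to the power
$$(1+A)-\frac{p(1-A)}2+\Big(\frac p2-1-pA\Big)+\frac{(p-2)A}2=0 .$$
This proves the claim.

**Step 4: fluctuations of the quadratic variation.** Let $\Gamma^r$ be the matrix with column blocks $\iota_b\hat\gamma_b^r$. Put
$$\bar\Sigma^r=\mathbb E\,\Gamma^r(\Gamma^r)^{\mathsf T},\qquad \mathsf D^{s,r}=\Gamma^s(\Gamma^r)^{\mathsf T}-\mathbb E\,\Gamma^s(\Gamma^r)^{\mathsf T}.$$
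If $s<r$ and $|I|=m_r$, then $\hat\gamma_I^s$ is $\mathcal M_{3I}$-measurable, while $\hat\gamma_I^r$ is centered given $\mathcal M_{3I}$. Hence
$$\mathbb E\,\Gamma^s(\Gamma^r)^{\mathsf T}=0\qquad(s\ne r).\tag{18}$$

Take $q=\max(p,\lambda)$. Group the columns by dyadic intervals $I$ of length $\max(m_r,m_s)$. If $s\ge r$, then $|\hat\gamma_I^s|\le4\beta_s$. If $s<r$, then (4) gives
$$\big\|\max_I|\hat\gamma_I^s|\big\|_{2q}\lesssim\beta_s+w_s\sqrt{m_r},$$
where $w_0=1$ and $w_s=m_s^{-A}$ for $s\ge1$.

Symmetrization, as in the proof of Lemma 8, gives
$$\|\mathsf D^{s,r}V\|_q\lesssim\big\|\max_I|\hat\gamma_I^s|\big\|_{2q}\,\|(\Gamma^r)^{\mathsf T}V\|_{2q}.$$
To bound the last factor, regroup the columns by intervals of length $m_r$. Then $|(\Gamma^r)^{\mathsf T}V|^2$ is a sum of piecewise independent terms, each at most $16h\beta_r^2|V|^2$, with total mean $|(\bar\Sigma^r)^{1/2}V|^2$. By (4),
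$$\|\mathsf D^{s,r}V\|_q\lesssim\big(\beta_s+1_{s<r}\,w_s\sqrt{m_r}\big)\big(|(\bar\Sigma^r)^{1/2}V|+\beta_r|V|\big).\tag{19}$$

**Step 5: the case $d=1$.** Each $\hat\gamma_b^s(\hat\gamma_b^r)^{\mathsf T}$ is a scalar, so $\mathsf D^{s,r}=\mathsf D^{r,s}$. We may therefore always use (19) with $s\ge r$.

Take $\Gamma=\sum_r\Gamma^r$. By (18), $\bar\Sigma=\sum_r\bar\Sigma^r$. So (7) holds on the whole space with $\alpha=C\lambda^C\beta$. Also $\operatorname{tr}\bar\Sigma\lesssim n\beta^2$. Lemma 7 and (6) give $\|U_k^{\mathsf T}(M-G)\|_q\lesssim\beta$ for every $k$.

**Step 6: the case $d\ge2$.** Let $\Gamma$ be the vertical stack of the matrices $\Gamma^r/\beta_r$. By (18), $\bar\Sigma$ is block diagonal, with blocks $\bar\Sigma^r/\beta_r^2$. So the coordinate subspace $\mathcal V_r$ of level $r$ is invariant. Also $\operatorname{tr}\bar\Sigma\lesssim n$.

For every retained level, (17) gives $m_s^{1/2-A}\le m_*^{(1-A)/2}\le\beta$. Hence $w_s/\beta_s\le1/\beta$. For $V$ with columns in $\mathcal V_r$, (19) now yields
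$$\|(\Sigma-\bar\Sigma)V\|_q\lesssim\Big(1+\frac{\sqrt{m_r}}\beta\Big)\big(|\bar\Sigma^{1/2}V|+|V|\big)\le\frac{2\beta}{\beta_r}\big(|\bar\Sigma^{1/2}V|+|V|\big).$$
Thus (7) holds on $\mathcal V_r$ with $\alpha=C\lambda^C\beta/\beta_r\ge1$. Let $M^r$ and $G^r$ be the level-$r$ components of $M$ and $G$. Lemma 7 and (6) give
$$\|\beta_rU_k^{\mathsf T}(M^r-G^r)\|_q\lesssim\sqrt d\,\beta .$$
The $G^r$ are jointly Gaussian, and $\sum_r\beta_rU_k^{\mathsf T}M^r$ is the $k$th partial sum of the truncated integrals.

In both cases, each partial sum of the truncated integrals is within negligible $L^q$ distance of a centered Gaussian process. Taking the maximum over $k$ costs $n^{1/q}\le e$. Steps 1 and 3 and (2) complete the proof. ∎

### 6.3 Decoupling the heavy part

Return to the original variables $\eta_b$, and let $\eta'$ be an independent copy of $\eta$. Let $\chi_b$ be the indicator that $|Y_b(\eta_b)|>\beta$ or $|Y_b(\eta_b')|>\beta$. Let $\sigma_b$ exchange $\eta_b$ and $\eta'_b$ if $\chi_b=1$, and do nothing otherwise. The $\sigma_b$ are commuting measure-preserving involutions, and they preserve all the indicators $\chi_c$.

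Put $(\tilde\eta,\tilde\eta')=\sigma_1\cdots\sigma_K(\eta,\eta')$. Then $\tilde\eta$ and $\tilde\eta'$ are independent copies of $\eta$, and
$$H(\eta)=H(\tilde\eta').$$

**Lemma 11.** $\|(\Phi(\eta)-\Phi(\tilde\eta))^\star\|_p$ is negligible.

*Proof.* By (12), $\sum_b\mathbb E\chi_b\le Cn\beta^{-p}$. Let $K_0=C'(n\beta^{-p}+\lambda)$ with $C'$ large, and let $\mathcal E=\{\sum_b\chi_b>K_0\}$. Chernoff's bound gives $\mathbb P(\mathcal E)\le n^{-4p}$.

*The event $\mathcal E$.* Couple $\Phi(\eta)$ with $\Phi^g$ as in Proposition 10. Since $\|(\Phi^g)^\star\|_{2p}\le Cn$, Hölder's inequality shows that $\|\Phi(\eta)^\star1_{\mathcal E}\|_p$ is negligible. The same holds for $\tilde\eta$.

*The terms $\hat Y_b$.* The differences $\hat Y_b(\eta_b)-\hat Y_b(\tilde\eta_b)$ are independent, centered and bounded by $2\beta$. When $\chi_b=1$, at least one of the two uncentered truncated values is zero. So their second moments sum to at most
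$$2\sum_b\mathbb P(|Y_b|>\beta)\,\mathbb E|Y_b|^2\le Cn\beta^{-p}L\le CdL^2\le Cd\beta^2,$$
by (11). By Burkholder's inequality and (4), their maximal partial sum is negligible.

*The terms $R_b$.* Put $\mathbf R=\sum_b\iota_bR_b=(R_I)_I$. We have $Q_bR_I=Q_bX_{I\setminus b}+1_{b\subset I}Q_bR_b$. For each dyadic length $m$, (8) gives
$$\sum_{|I|=m}\|Q_bX_{I\setminus b}\|_p^2\le C\sum_{j\in b}\Big(\sum_{i\notin b}\delta(i-j)\Big)^2\le CL^{1-2a}.$$
Hence $\|Q_b\mathbf R\|_p\lesssim L^{1/2-a}$.

Let $\sigma_b$ act on functions by composition. Let $\mathcal G_b$ be the $\sigma$-field of events invariant under all $\sigma_c$ with $c>b$. Conditional expectation given $\mathcal G_b$ is $\prod_{c>b}(1+\sigma_c)/2$. So the martingale differences of $\mathbf R(\eta)$ in this filtration are
$$\mathsf d_b=\Big(\prod_{c>b}\frac{1+\sigma_c}2\Big)\frac{1-\sigma_b}2\,\mathbf R .$$
They satisfy $\|\mathsf d_b\|_p\le\|Q_b\mathbf R\|_p$, and $\mathsf d_b=0$ unless $\chi_b=1$. Since $\mathcal E\in\mathcal G_0$, the Burkholder and Hölder inequalities give
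$$\big\|1_{\mathcal E^c}(\mathbf R(\eta)-\mathbb E[\mathbf R\mid\mathcal G_0])\big\|_p\le CK_0^\kappa\Big(\sum_b\|\mathsf d_b\|_p^p\Big)^{1/p}\lesssim\big(\sqrt n\,\beta^{1-p/2}+n^{1/p}\big)L^{\kappa-a}.$$
This is negligible by (11). The same bound holds with $\tilde\eta$ in place of $\eta$, because $\mathbb E[\mathbf R\mid\mathcal G_0]$ is invariant under the swaps. Finally, (5) gives $(R(\eta)-R(\tilde\eta))^\star\le\sqrt h\,|\mathbf R(\eta)-\mathbf R(\tilde\eta)|$. ∎

By Lemma 11, the sequence of block sums $H(\eta)+\Phi(\eta)$ is within negligible distance of $H(\tilde\eta')+\Phi(\tilde\eta)$. The two terms of the latter are independent, so its $\Delta_p$ is at most $\Delta_p(H)+\Delta_p(\Phi)$. Now (2), (13) and Proposition 10 prove Theorem 1. ∎

## 7. Proofs of the corollaries

As in [BLW], we truncate and pass to a slightly higher moment. Let $\pi_t$ be the projection onto the ball of radius $t$, and put $X_i^t=\pi_tX_i-\mathbb E\pi_tX_i$. Choose $q>p$ close to $p$, and $A'<(1+A)p/q-1$ close to $A$, so that $(q,A')$ is in case (i) of Theorem 1. Define
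$$u(t,k)=t^{p/q-1}\sup_i\|\pi_tX_i-\pi_tX_i^{(i-k)}\|_q,\qquad\vartheta(t)=\sum_k(1+|k|)^{A'}u(t,k).$$
Then
$$u(t,k)^q\le t^{p-q}\sup_i\mathbb E\min\big(|X_i-X_i^{(i-k)}|,2t\big)^q\le C\delta(k)^p.\tag{20}$$
By Hölder's inequality on dyadic ranges of $k$, the series $\sum_k(1+|k|)^{A'}\delta(k)^{p/q}$ converges, uniformly under (1).

The sequence $X^t$ satisfies (1) with exponents $(q,A')$ and constant $t^{1-p/q}\vartheta(t)$. For fixed $d$ and $t=n^{1/p}$, Theorem 1 gives
$$\Delta_q(X^t)\le C\,t\,\vartheta(t).\tag{21}$$

The map $x\mapsto x-\pi_tx$ is 1-Lipschitz and vanishes on the ball. By Hölder's inequality, the $L^2$ dependence measure of $X-X^t$ is at most $\delta(k)\,(2\max_i\mathbb P(|X_i|>t))^\kappa$. Apply (8) in $L^2$, and then (3) to $(X-X^t)^g$. For every $s>2$ we get
$$\mathcal W_s(X^g,(X^t)^g)\le C_s\,t\,\big(n\max_i\mathbb P(|X_i|>t)\big)^\kappa.\tag{22}$$

**Proof of Corollary 4.** The integrability assumption gives
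$$n\max_i\mathbb P(|X_i|>t)\to0,\qquad n\max_i|\mathbb E\pi_tX_i|=o(t),\qquad t^{p-q}\max_i\mathbb E|\pi_tX_i|^q\to0 .$$
For the last statement, split at $|X_i|^p=\epsilon n$ and let $\epsilon\to0$. The first two statements give $(X-X^t)^\star=o_{\mathbb P}(t)$. The third gives $u(t,k)\to0$ for each $k$, so $\vartheta(t)\to0$. Now (21) and (22) prove (a).

For (b), let $I=[1,k]$ and assume $a<1/2$ as before. We have
$$X_I-D_I=\sum_{j\notin I}P_jX_I-\sum_{j\in I}P_jX_{I^c}.$$
Since $P_j=P_jQ_J$ for $j\in J$, (9) bounds its $L^2$ norm by $Cn^{1/2-a}$. So (2) gives
$$\mathcal W_p(X^g,D^g)\le C\sqrt\lambda\,n^{1/2-a}=o(n^{1/p}).\tag{23}$$
The $D_j$ are uncorrelated, which proves (b).

For (c), assume $1-2/p<A<1$. We have $\mathbb ES_k^2=\sum_j\|P_jS_k\|_2^2$. For $j\in[1,k]$, the $j$th term differs from $\mathbb ED_j^2$ by at most $2\Theta_0\Theta_{k+1-j}$. The other terms sum to at most $\Theta_0\sum_{i=1}^k\sum_{j\notin[1,k]}\delta(i-j)\le Cn^{1-A}$. Thus
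$$\Big|\mathbb ES_k^2-\sum_{j=1}^k\mathbb ED_j^2\Big|\le Cn^{1-A}.$$
The values of $\mathbb B$ at these two times differ by $O_{\mathbb P}(\sqrt{n^{1-A}\lambda})=o_{\mathbb P}(n^{1/p})$, uniformly in $k$. So (c) follows from (b). ∎

**Proof of Corollary 5.** Let $I_r=(2^r,2^{r+1}]$ and $t_r=2^{r/p}$. For $x\ge0$ we have $\sum_rt_r^{p-q}\min(x,2t_r)^q\le Cx^p$. By stationarity and (20), $\sum_ru(t_r,k)^q\le C\delta(k)^p$. Minkowski's inequality then gives $\sum_r\vartheta(t_r)^q<\infty$. Moreover,
$$\sum_r2^r\,\mathbb P(|X_0|>t_r)<\infty,\qquad2^r|\mathbb E\pi_{t_r}X_0|=o(t_r).$$

For $i\in I_r$, put $\tilde X_i=E_{I_r}X_i^{t_r}$. These stretches are independent over $r$. By (10) with exponent $q$, we have $\|(X^{t_r}-\tilde X)^\star\|_q\le Ct_r\vartheta(t_r)$ on $I_r$. By the Borel–Cantelli lemma, $(X-\tilde X)^\star=o(t_r)$ on $I_r$, almost surely.

The bound (23) also holds with $D_j=\sum_{i\in\mathbb Z}P_jX_i$, by the same computation, and then $\operatorname{Cov}D_j=\Sigma_\infty$. Combine the bound on $X^{t_r}-\tilde X$ with (21), with (22) for $s=1/\kappa$, and with (23). This couples $(\tilde X_i)_{i\in I_r}$ with i.i.d. $N(0,\Sigma_\infty)$ vectors so that the maximal errors $e_r$ satisfy $\sum_r\mathbb P(e_r>\epsilon t_r)<\infty$ for every $\epsilon>0$.

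Realize these couplings independently. The Borel–Cantelli lemma and the geometric growth of $t_r$ give the claim.

For sharpness, let $A\le\kappa$, take standard normal innovations, and put
$$X_i=\sum_{k\ge0}(c_k-c_{k-1})\varepsilon_{i-k},\qquad c_k=(k+1)^{-A}\ \ (k\ge0),\quad c_{-1}=0.$$
Then (1) holds and $\Sigma_\infty=0$. But $S_n$ is Gaussian with variance at least $\sum_{k=0}^{n-1}c_k^2\ge n^{2/p}$, so it is not $o(n^{1/p})$. ∎

## 8. Proof of Theorem 2

We may assume $G$ is centered, since centering reduces each $L^2$ error. By scaling, it suffices to construct examples with $\Theta\le C(p,A)$.

**The moment obstruction.** Let $m=\lfloor n/d\rfloor$. Give each coordinate $j$ its own stretch of $m$ times. On that stretch put $X_i=m^{1/p}\varepsilon_ie_j$, where $\varepsilon_i$ equals $\pm1$ with probability $1/(2m)$ each, and $0$ otherwise. At unused times put $X_i=0$, here and below.

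Each coordinate of $m^{-1/p}S_n$ is integer valued with variance one. A centered Gaussian variable within $L^2$ distance $1/2$ of it has standard deviation in $[1/2,3/2]$. Its distance to $\mathbb Z$ is therefore bounded below in $L^2$; compare the lattice argument of Zhai [Z]. Hence $\|S_n-G_n\|_2\ge c\sqrt d\,m^{1/p}$.

This settles the cases $a\ge\kappa$ and $n/d<2$. From now on $a<\kappa$ and $n/d\ge2$, and the innovations are standard normal.

**The dependence obstruction for $d=1$.** Put $m=\lfloor n/2\rfloor$ and $\xi=m^{-1/2}\sum_{j=1}^m\varepsilon_j$. Let $X_i=m^{-1/2-A}\sin\xi$ for $m<i\le2m$. Then $\delta(k)\le Cm^{-1-A}1_{0<k<2m}$, so (1) holds. We have $S_n=m^{1/2-A}\sin\xi$. The law of $\sin\xi$ is at positive quadratic Wasserstein distance from the closed set of Gaussian laws, which gives the bound.

**The dependence obstruction for $d\ge2$.** Put
$$D=\lfloor d/2\rfloor,\qquad m=\big\lfloor(n/2d)^{1/(1+A)}\big\rfloor,\qquad K=\lceil m^A\rceil,$$
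so that $2mKD\le n$. Use $K$ successive rounds. In round $b$, give each $j\le D$ a stretch of $2m$ times.

- On the first $m$ times put $X_i=\varepsilon_ie_{2j-1}$. Let $\xi_{b,j}$ be $m^{-1/2}$ times the sum of these innovations.
- On the next $m$ times put $X_i=m^{-1/2-A}(\xi_{b,j}^2-1)e_{2j}$.

Then $\delta(0)\le C$, and $\delta(k)\le Cm^{-1-A}1_{0<k<2m}$ for $k\ne0$. So (1) holds.

Let $\epsilon=\max_k\|S_k-G_k\|_2$ and fix $j$. Put $\xi=(\xi_{b,j})_{b\le K}$ and $w=K^{-1/2}(|\xi|^2-K)$. Both are linear functions of the path $S$:

- $\xi_{b,j}$ is $m^{-1/2}$ times the increment of coordinate $2j-1$ over round $b$;
- $w$ is $m^{A-1/2}K^{-1/2}$ times coordinate $2j$ of $S_n$.

Let $(g,v)$ be the same linear functions of $G$, and put $\rho_j^2=\|g-\xi\|_2^2+\|v-w\|_2^2$. Then
$$\sum_j\rho_j^2\le\frac{4K\epsilon^2}m+\frac{m^{2A-1}\epsilon^2}K\le C\epsilon^2m^{A-1}.\tag{24}$$

Let $\psi(x)=|x|-\sqrt K$, which is even and 1-Lipschitz. The centered Gaussian vector $(g,v)$ has the same law as $(-g,-v)$, so $\mathbb E\,v\psi(g)=0$.

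On the other hand, $w=\psi(\xi)(|\xi|+\sqrt K)/\sqrt K$. Hence $\|\psi(\xi)\|_2\le\|w\|_2=\sqrt2$, and
$$\mathbb E\,w\psi(\xi)\ge\mathbb E\psi(\xi)^2\ge c .$$
The last bound is uniform in $K$, because $\psi(\xi)$ converges in law to $N(0,1/2)$. Therefore
$$c\le\mathbb E\,w(\psi(\xi)-\psi(g))+\mathbb E(w-v)\psi(g)\le\sqrt2\,\rho_j+\rho_j(\sqrt2+\rho_j).$$
So $\rho_j\ge c'>0$ for every $j$. By (24),
$$\epsilon\ge c\sqrt D\,m^{(1-A)/2}\ge c''\sqrt n\,(d/n)^{A/(1+A)}.\qquad∎$$
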